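# Which Littlewood–Paley–Stein functions are of weak type (1,1) on every complete manifold?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li, Li and Li proved that the full Poisson $g$-function is of weak type $(1,1)$ on every complete Riemannian manifold, with constant $2.0697\ldots$. We determine, up to absolute factors, the best geometry-independent weak $(1,1)$ constant of the $g$-function built from an arbitrary spectral profile. The estimate holds for Poisson functions of all orders, and for $e^{-t\Delta^\alpha}$ with any $0<\alpha<1$. For the gradient function of $e^{-t\Delta^\alpha}$, the best constant grows like $\sqrt{\log(1/(1-\alpha))}$ as $\alpha\to1$. For the heat semigroup the estimate fails on a three-manifold of bounded curvature. We also lower the Poisson constant to $2.0008$, and to $1.43$ for the spatial part.

## 1. Introduction

Let $M$ be a complete Riemannian manifold without boundary, with volume $\mu$, Laplacian $\Delta\ge0$ and Poisson semigroup $P_t=e^{-t\sqrt\Delta}$. Put
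$$
\mathfrak g f=\Big(\int_0^\infty t\big(|\partial_tP_tf|^2+|\nabla P_tf|^2\big)\,dt\Big)^{1/2},\qquad
\mathcal Hf=\Big(\int_0^\infty|\nabla e^{-t\Delta}f|^2\,dt\Big)^{1/2}.
$$
Let $\mathfrak g^\nabla$ be $\mathfrak g$ with the time derivative omitted. For an operator $T$, let $\|T\|_M\in[0,\infty]$ be the least $W$ such that
$$\lambda\,\mu\{|Tf|>\lambda\}\le W\|f\|_1$$
for all $\lambda>0$ and all complex $f\in L^1\cap L^2$.

### Known results

Coulhon, Duong and Li [CDL] proved that $\mathfrak g^\nabla$ and $\mathcal H$ are bounded on $L^p$, $1<p\le2$, on every $M$. They proved weak type $(1,1)$ under volume doubling and a heat kernel upper bound. Li, Li and Li [LLL] removed these hypotheses for the Poisson semigroup. Their constant, for real $f$, is $2.0697\ldots$ for $\mathfrak g$, and hence for $\mathfrak g^\nabla$. To my knowledge this is the best previous result, and the question for $\mathcal H$ was open.

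There are related results based on the obstacle problem. Ouyang, Spector and Stockdale [OSS] obtained the constant $2$ for the Riesz transform on $\mathbb R^n$, and Chen, Jiang, Li and Li [CJLL] obtained it on every $M$. Abstract criteria are given in [Ou, BHV]. Spector and Stockdale [SS] obtained dimension-free estimates on $\mathbb R^n$ for square functions of resolvent powers, without spatial derivatives.

### New results

Let $\psi\in L^2((0,\infty),dt/t)$ be bounded, and set $\psi(0)=0$. Define
$$
g_\psi f=\Big(\int_0^\infty\big(|\nabla\Delta^{-1/2}\psi(t\Delta)f|^2+|\psi(t\Delta)f|^2\big)\frac{dt}t\Big)^{1/2}.
$$
For a finite positive Borel measure $\nu$ on $\mathbb R$, define
$$
S_\nu f=\Big(\int_{\mathbb R}\big(|\nabla\Delta^{-1/2-i\xi}f|^2+|\Delta^{-i\xi}f|^2\big)\,d\nu(\xi)\Big)^{1/2}.
$$
All these operators are taken to vanish on $\ker\Delta$. We write $g_\psi^\nabla$ and $S_\nu^\nabla$ when only the gradient term is kept.

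Let $\widehat\psi(\xi)=\int_0^\infty\psi(t)t^{i\xi}\,dt/t$, in the $L^2$ sense. By the spectral theorem, the same transform takes $t\mapsto\psi(t\Delta)f$ to $\widehat\psi(\xi)\Delta^{-i\xi}f$. Plancherel's theorem therefore gives, almost everywhere,
$$
g_\psi f=S_\nu f,\qquad g^\nabla_\psi f=S^\nabla_\nu f,\qquad\text{where } d\nu=|\widehat\psi(\xi)|^2\,\frac{d\xi}{2\pi}. \tag{1}
$$
The profile $\psi(y)=\sqrt y\,e^{-\sqrt y}$ gives $g_\psi=\sqrt2\,\mathfrak g$. The profile $\psi(y)=\sqrt y\,e^{-y}$ gives $g^\nabla_\psi=\mathcal H$.

**Theorem 1.** *Put*
$$N(\nu)=\Big(\int_{\mathbb R}\frac{e^{\pi|\xi|}}{1+|\xi|}\,d\nu(\xi)\Big)^{1/2}\in[0,\infty].$$
*There are absolute constants $c,C>0$, and a connected complete three-manifold $M_0$ of bounded sectional curvature, such that for every $\nu$*
$$
c\,N(\nu)\le\|S^\nabla_\nu\|_{M_0}\le\sup_M\|S_\nu\|_M\le C\,N(\nu).
$$
*In particular, $g_\psi$ (or $g_\psi^\nabla$) is of weak type $(1,1)$ on every complete manifold if and only if*
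$$\int_{\mathbb R}|\widehat\psi(\xi)|^2\,\frac{e^{\pi|\xi|}}{1+|\xi|}\,d\xi<\infty .$$

**Corollary 2.**

(a) *If $\psi(y)=y^{k/2}e^{-y^\alpha}$ with $k>0$ and $0<\alpha<1$, then $\sup_M\|g_\psi\|_M<\infty$. This includes, for every integer $k\ge1$, the Poisson function*
$$\Big(\int_0^\infty t^{2k-1}\big(|\partial_t^kP_tf|^2+|\nabla\partial_t^{k-1}P_tf|^2\big)\,dt\Big)^{1/2}.$$

(b) *Let $\mathcal H_\alpha f=(\int_0^\infty|\nabla e^{-(t\Delta)^\alpha}f|^2dt)^{1/2}$. Uniformly for $\frac12\le\alpha<1$,*
$$\sup_M\|\mathcal H_\alpha\|_M\asymp\Big(\log\frac e{1-\alpha}\Big)^{1/2}.$$

(c) *The heat function $\mathcal H$ is not of weak type $(1,1)$ on $M_0$.*

(d) *On every $M$, $\ \|\Delta^{i\xi}\|_M\le C(1+|\xi|)^{-1/2}e^{\pi|\xi|/2}$.*

Thus the geometric hypotheses in [CDL] cannot simply be dropped for the heat semigroup. For the Poisson semigroup we improve the constant of [LLL].

**Theorem 3.** *For every $M$, every complex $f\in L^1(M)$ and every $\lambda>0$,*
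$$
\lambda\mu\{\mathfrak gf>\lambda\}\le2\sqrt K\,\|f\|_1,\qquad
\lambda\mu\{\mathfrak g^\nabla f>\lambda\}\le2\sqrt{K_\nabla}\,\|f\|_1,
$$
*where*
$$K=1+\frac1{441\pi},\qquad K_\nabla=\frac1\pi\Big(\arctan\sqrt5+\frac{11\sqrt5}{54}\Big).$$
*Numerically, $2\sqrt K<2.0008$ and $2\sqrt{K_\nabla}<1.43$.*

These two numerical constants are not claimed to be optimal.

### Method and credit

Outside a small set, we replace the heat flow of $f$ by a heat flow whose source has bounded time integral at each point. Everything then reduces to $L^2$ estimates.

The exceptional set comes from an obstacle problem, as in [OSS]. We use the penalization of Brézis and Strauss, as presented in [BHV]. The use of a killing potential built from the obstacle solution, together with Mellin analysis, is due to Spector and Stockdale [SS]. On $\mathbb R^n$ they prove, in essence, the non-gradient half of Proposition 5 below, averaged in $\xi$. The gradient estimate and the estimates at each individual $\xi$ are new here. Expanding multipliers in imaginary powers goes back to Cowling [Co].

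The lower bound uses time delays, an idea from the ergodic counterexamples of Ornstein [Or] and Tao [Ta].

Throughout, $c$, $C$ and the constants in $\asymp$ are absolute. By Fatou's lemma, a weak-type inequality survives passage to an almost everywhere lower limit. It therefore also survives local convergence in measure.

## 2. A space–time decomposition

In Sections 2–4, fix $0\ne f\in L^1\cap L^2$ and $a,\varepsilon>0$. Put $L=\Delta+\varepsilon$ and $v(t)=e^{-tL}f$. For an $L^2$-valued function $h$ and a scalar function $\rho$, write
$$h[\rho]=\int_0^\infty\rho(t)h(t)\,dt.$$

**Lemma 4.** *There are a set $\Omega$ with $\mu(\Omega)\le\|f\|_1/a$ and bounded potentials $V_n\ge0$ such that the functions*
$$
F_n(t)=V_ne^{-t(L+V_n)}f,\qquad
w_n(t)=v(t)-e^{-t(L+V_n)}f=\int_0^te^{-(t-r)L}F_n(r)\,dr
$$
*have the following properties.*

(i) *Almost everywhere, $\int_0^\infty|F_n(t)|\,dt\le\sigma_n$, where $0\le\sigma_n\le a$ and $\|\sigma_n\|_1\le\|f\|_1$.*

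(ii) *If $\int_0^\infty|\rho(t)|e^{-\varepsilon t}dt<\infty$, then $w_n[\rho]$ converges in $L^2$. The limit equals $v[\rho]$ a.e. on $\Omega^c$.*

(iii) *Let $\rho$ be as in (ii), let $D=\nabla$ or $D=L$, and suppose $v[\rho]$ and $w_n[\rho]$ lie in the $L^2$ domain of $D$. Along any subsequence on which $\|Dw_n[\rho]\|_2$ is bounded, $Dw_n[\rho]\to Dv[\rho]$ weakly in $L^2(\Omega^c)$.*

*Proof.* The two expressions for $w_n$ agree by Duhamel's formula. The map
$$u\mapsto(L+n)^{-1}\big(|f|+(nu-a)_+\big)$$
is a contraction of the positive cone of $L^1\cap L^2$, with constant $n/(n+\varepsilon)$. Its fixed point $u_n$ satisfies
$$Lu_n+\sigma_n=|f|,\qquad\sigma_n=\min(nu_n,a).$$
The fixed point equation gives $\|nu_n\|_1\le\|f\|_1+\|(nu_n-a)_+\|_1$. This says that $\|\sigma_n\|_1\le\|f\|_1$.

Let $h=(u_{n+1}-u_n)_+$. On $\{h>0\}$ we have $\sigma_{n+1}\ge\sigma_n$. Testing the difference of the two equations against $h$ gives $\|\nabla h\|_2^2+\varepsilon\|h\|_2^2\le0$. Hence $u_n$ decreases to some $u\ge0$.

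Put $\Omega=\{u>0\}$. On $\Omega$ we have $\sigma_n\to a$, so Fatou's lemma gives $a\mu(\Omega)\le\|f\|_1$.

Set $V_n=\min(n,a/u_n)$, with $V_n=n$ where $u_n=0$. Then $V_n$ increases with $n$, $V_nu_n=\sigma_n$, and $(L+V_n)u_n=|f|$. By Trotter's formula, the operators $e^{-t(L+V_n)}$ preserve positivity and decrease with $n$ on nonnegative functions. So $b_n(t)=e^{-t(L+V_n)}f$ satisfies
$$\int_0^\infty|b_n(t)|\,dt\le(L+V_n)^{-1}|f|=u_n .$$
This proves (i).

By monotonicity and linearity, $b_n(t)$ converges in $L^2$ to some $b(t)$. Also $\|b_n(t)\|_2\le e^{-\varepsilon t}\|f\|_2$. Hence $b_n[\rho]\to b[\rho]$ and $\int_0^\infty|b|\,dt\le u$. Thus $b[\rho]=0$ on $\Omega^c$, which proves (ii).

In (iii), closedness of $D$ shows that $b[\rho]\in\operatorname{Dom}D$ and that $Db_n[\rho]\to Db[\rho]$ weakly. The gradient of a $W^{1,2}_{\rm loc}$ function vanishes a.e. on its zero set. Since $\operatorname{Dom}L\subset W^{2,2}_{\rm loc}$, one or two applications of this fact give $Db[\rho]=0$ a.e. on $\Omega^c$. ∎

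Suppose that, for each $a$, a function $h$ satisfies $\int_{\Omega^c}|h|^2\,d\mu\le\kappa a\|f\|_1$. Chebyshev's inequality with $a=\lambda/\sqrt\kappa$ then gives
$$
\lambda\mu\{|h|>\lambda\}\le\Big(\frac\lambda a+\frac{\kappa a}\lambda\Big)\|f\|_1=2\sqrt\kappa\,\|f\|_1. \tag{2}
$$

## 3. The upper bound in Theorem 1

**Proposition 5.** *For every $\xi\in\mathbb R$,*
$$
\int_{\Omega^c}\big(|\nabla L^{-1/2-i\xi}f|^2+|L^{-i\xi}f|^2\big)\,d\mu\le C\,\frac{e^{\pi|\xi|}}{1+|\xi|}\,a\|f\|_1 .
$$

*Proof.* **Step 1: a seminorm on multipliers.** Fix $n$. For a bounded continuous $m$ on $(0,\infty)$, let $[m]_*$ be the least constant such that
$$
\Big\|\int_0^\infty m(rL)F(r)\,dr\Big\|_2\le[m]_*\,(a\|f\|_1)^{1/2}
$$
for all $F\in L^1((0,\infty);L^2)$ with $\int_0^\infty|F|\,dr\le\sigma_n$. We need three facts.

(A) *We have $[1]_*\le1$, and $[y^{i\tau}m]_*=[m]_*$ for real $\tau$.*

Indeed, $\|\sigma_n\|_2^2\le a\|f\|_1$, the operator $L^{i\tau}$ is unitary, and $r^{i\tau}$ can be absorbed into $F$.

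(B) *If $m\in C^1$ and $|m(y)|+|ym'(y)|\le B\min(y/y_0,y_0/y)^{1/2}$ for some $y_0>0$, then $[m]_*\le CB$.*

The function $s\mapsto m(e^s)$ has $H^1(\mathbb R)$ norm at most $CB$. Hence $m(y)=\int h(\tau)y^{i\tau}d\tau$ with $\|h\|_1\le CB$, and (A) applies.

(C) *If $\phi\in C_c^\infty([0,\infty))$, then $[\phi(\cdot/y_0)]_*\le C_\phi$ for all $y_0>0$.*

Let $m_0(y)=(1-e^{-y})/y$. Fact (B) applies to every dilate of $\phi-\phi(0)m_0$, so it is enough to treat $m_0$. Put $A_r=m_0(rL)=r^{-1}\int_0^re^{-sL}ds$. For $r'\le r$ and $h\ge0$ we have $A_rA_{r'}h\le2A_{2r}h$. By symmetry in $r$ and $r'$,
$$
\begin{aligned}
\Big\|\int A_{r/y_0}F(r)\,dr\Big\|_2^2
&\le2\iint_{r'<r}\big\langle|F(r)|,A_{r/y_0}A_{r'/y_0}|F(r')|\big\rangle\,dr'\,dr\\
&\le4\int\big\langle|F(r)|,A_{2r/y_0}\sigma_n\big\rangle\,dr\le4a\|f\|_1 .
\end{aligned}
$$

**Step 2: the symbol.** Let $z=\beta+i\xi$ with $\beta\in\{\frac12,1\}$, and put $R=1+|\xi|\asymp|z|$. Take $\rho(t)=t^{z-1}$. Then $v[\rho]=\Gamma(z)L^{-z}f$. Duhamel's formula and Fubini's theorem give
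$$
L^\beta w_n[\rho]=\int_0^\infty m_z(rL)\,r^{i\xi}F_n(r)\,dr, \tag{3}
$$
where $m_z$ is the bounded function
$$m_z(y)=y^\beta I(y),\qquad I(y)=\int_0^\infty(1+s)^{z-1}e^{-ys}\,ds.$$
We claim that
$$[m_z]_*\le CR^{\beta-1}. \tag{4}$$
Fix a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

For small $y$, write $I(y)=e^y(\int_0^\infty-\int_0^1)t^{z-1}e^{-yt}dt$. This gives
$$
m_z(y)=\Gamma(z)y^{-i\xi}e^y-y^\beta e^y\sum_{k\ge0}\frac{(-y)^k}{k!\,(z+k)} .
$$
On $[0,2]$ the sum and its derivative are $O(1/R)$. Also $|\Gamma(z)|=|\Gamma(z+1)|/|z|\le1/|z|$. Facts (A), (B) and (C) now give $[\chi m_z]_*\le C/R$.

For $y\ge1$ we have
$$|I(y)|+|yI'(y)|\le C\min(1/y,1/R). \tag{5}$$
To see this, note that $I$ and $-yI'$ have the form $\int_0^\infty(1+s)^{z-1}\phi(ys)\,ds$, with $\phi(u)=e^{-u}$ and $\phi(u)=ue^{-u}$ respectively. The bound $C/y$ follows from $|(1+s)^{z-1}|\le1$. Integration by parts rewrites the integral as
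$$-\frac1z\Big(\phi(0)+\int_0^\infty(1+u/y)^z\phi'(u)\,du\Big),$$
which is $O(1/R)$.

If $\beta=\frac12$, then by (5) the function $(1-\chi)m_z$ satisfies (B) with $y_0=R$ and $B=CR^{-1/2}$.

If $\beta=1$, then $m_z(y)=\int_0^\infty(1+u/y)^{i\xi}e^{-u}du$, so $|m_z-1|+|ym_z'|\le2R/y$. Use this for $y\ge2R$, and use (5) for $1\le y\le2R$. It follows that
$$(1-\chi(y))\,m_z(y)-\big(1-\chi(y/R)\big)$$
satisfies (B) with $y_0=R$ and $B=C$. The subtracted term is controlled by (A) and (C). This proves (4).

**Step 3: conclusion.** Combine (3), (4), Lemma 4(iii) and the inequality $\|\nabla h\|_2\le\|L^{1/2}h\|_2$. We obtain
$$
\begin{aligned}
|\Gamma(\tfrac12+i\xi)|^2\int_{\Omega^c}|\nabla L^{-1/2-i\xi}f|^2\,d\mu&\le CR^{-1}a\|f\|_1,\\
|\Gamma(1+i\xi)|^2\int_{\Omega^c}|L^{-i\xi}f|^2\,d\mu&\le Ca\|f\|_1 .
\end{aligned}
$$
Finally, $|\Gamma(\frac12+i\xi)|^2=\pi/\cosh\pi\xi\asymp e^{-\pi|\xi|}$ and $|\Gamma(1+i\xi)|^2=\pi\xi/\sinh\pi\xi\asymp Re^{-\pi|\xi|}$. ∎

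The set $\Omega$ does not depend on $\xi$. Integrating Proposition 5 against $\nu$ and using (2) gives the bound $CN(\nu)$ for the function $S_\nu$ formed with $L$ in place of $\Delta$.

Now let $\varepsilon\to0$. If $f\perp\ker\Delta$, the spectral theorem shows that $\nabla L^{-1/2-i\xi}f$ and $L^{-i\xi}f$ converge in $L^2(\nu\otimes\mu)$ to their counterparts for $\Delta$. So the bound holds for $S_\nu f$.

In general, let $\Pi f=\lim_{t\to\infty}e^{-t\Delta}f$ be the projection onto $\ker\Delta$. Then $\|\Pi f\|_1\le\|f\|_1$ and $S_\nu f=S_\nu(f-\Pi f)$. This proves the upper bound in Theorem 1.

## 4. Proof of Theorem 3

Put
$$
\eta_t(s)=\frac t{2\sqrt\pi}s^{-3/2}e^{-t^2/4s},\qquad\gamma_t(s)=(\pi s)^{-1/2}e^{-t^2/4s}.
$$
Then $\partial_t\eta_t=-\partial_s\gamma_t$. By subordination, $U(t):=e^{-t\sqrt L}f=v[\eta_t]$ and $L^{-1/2}U(t)=v[\gamma_t]$.

Fix $n$ and omit it from the notation. Set
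$$Y(t)=w[\eta_t]=e^{-t\sqrt L}f-e^{-t\sqrt{L+V}}f,\qquad G(t)=F[\eta_t],\qquad J(t)=F[\gamma_t].$$
From $w'+Lw=F$ and integration by parts,
$$LY=Y''+G,\qquad Lw[\gamma_t]=J-Y'. \tag{6}$$

**Two energy identities.** By (6),
$$
\begin{aligned}
\tfrac12\big(\|Y\|_2^2\big)''&=\|Y'\|_2^2+\|L^{1/2}Y\|_2^2-\operatorname{Re}\langle G,Y\rangle,\\
\big(\|Y'\|_2^2-\|L^{1/2}Y\|_2^2\big)'&=-2\operatorname{Re}\langle G,Y'\rangle .
\end{aligned}
$$
By the spectral theorem, $\|Y\|_2$, $t\|Y'\|_2$ and $t\|L^{1/2}Y\|_2$ tend to $0$ as $t\to0$ and decay exponentially as $t\to\infty$. Integrate the two identities against $t\,dt$ and $t^2dt/2$ respectively. There are no boundary terms, and we get
$$
\int_0^\infty t\big(\|Y'\|_2^2+\|L^{1/2}Y\|_2^2\big)dt=\operatorname{Re}\int_0^\infty t\langle G,Y\rangle\,dt, \tag{7}
$$
$$
\int_0^\infty t\|L^{1/2}Y\|_2^2\,dt=\frac12\operatorname{Re}\int_0^\infty t\langle G,Y-tY'\rangle\,dt. \tag{8}
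$$

**A bilinear bound.** For a function $k\ge0$ on $(0,\infty)$, put
$$Q(k)=\operatorname{Re}\int_0^\infty\!\!\int_0^\infty\frac1r\,k\Big(\frac sr\Big)\langle F(r),w(s)\rangle\,ds\,dr.$$
Duhamel's formula and Lemma 4(i) give, almost everywhere,
$$\int_0^s|w(\tau)|\,d\tau\le\int_0^se^{-\tau L}\sigma_n\,d\tau\le as\qquad(s>0).$$
Let $k^*$ be the least nonincreasing majorant of $k$. It is a superposition of indicators of intervals $(0,s)$. Hence $\int_0^\infty r^{-1}k^*(s/r)|w(s)|\,ds\le a\int k^*$, and so
$$Q(k)\le a\|f\|_1\int_0^\infty k^*(u)\,du. \tag{9}$$

We use three Gaussian integrals:
$$
\int_0^\infty t\,\eta_t(r)\eta_t(s)\,dt=\frac2\pi\frac{\sqrt{rs}}{(r+s)^2},\qquad
\int_0^\infty t\,\gamma_t(r)\gamma_t(s)\,dt=\frac2\pi\frac{\sqrt{rs}}{r+s}\le\frac1\pi,
$$
$$
\int_0^\infty t\,\eta_t(r)\frac{t^2}{4s}\eta_t(s)\,dt=\frac4\pi\frac{r^{3/2}s^{1/2}}{(r+s)^3}.
$$
The uses of Fubini's theorem below are legitimate. Each kernel multiplying $\langle F(r),w(s)\rangle$ has absolute $t$-integral $O(1/s)$. For fixed $n$ we have $F\in L^1(L^2)$ and $\|w(s)\|_2=O(\min(s,e^{-\varepsilon s}))$.

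**The spatial part.** We have $(1-t\partial_t)\eta_t(s)=\frac{t^2}{2s}\eta_t(s)$. So the right side of (8) is $Q(k_1)$, where
$$k_1(u)=\frac4\pi\frac{\sqrt u}{(1+u)^{3}}.$$
This function increases up to $u=1/5$ and then decreases. The substitution $u=\tan^2\phi$ gives
$$
\int_0^\infty k_1^*=\tfrac15k_1(\tfrac15)+\int_{1/5}^\infty k_1
=\frac{5\sqrt5}{54\pi}+\frac1\pi\Big(\arctan\sqrt5+\frac{\sqrt5}9\Big)=K_\nabla .
$$
Thus
$$\int_0^\infty t\|\nabla Y\|_2^2\,dt\le K_\nabla\,a\|f\|_1. \tag{10}$$

**The full function.** We will see that $J$ vanishes on $\Omega^c$ in the limit, so we may subtract a multiple of it from $Y'$. For real $\theta$, identity (7) and the relation $Y'=-w[\partial_s\gamma_t]$ give
$$
\int_0^\infty t\big(\|Y'-\theta J\|_2^2+\|L^{1/2}Y\|_2^2\big)dt=Q(k_2)+\theta^2\int_0^\infty t\|J\|_2^2\,dt,
$$
where
$$
k_2(u)=\frac2\pi\frac{\sqrt u}{(1+u)^2}+2\theta\,\frac d{du}\Big(\frac2\pi\frac{\sqrt u}{1+u}\Big)
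=\frac2\pi\,\frac{\theta+(1-\theta)u}{\sqrt u\,(1+u)^2}.
$$
Since $\int_0^\infty u^{\pm1/2}(1+u)^{-2}du=\pi/2$, we have $\int k_2=1$.

Choose $\theta=1/21$. Then $k_2>0$, and $k_2'$ has the sign of $-(60u^2-15u+1)$, which is negative for all $u$. So $k_2^*=k_2$. The second Gaussian integral gives $\int_0^\infty t\|J\|_2^2\,dt\le\|\sigma_n\|_2^2/\pi\le a\|f\|_1/\pi$. Hence
$$\int_0^\infty t\big(\|Y'-\theta J\|_2^2+\|\nabla Y\|_2^2\big)dt\le K\,a\|f\|_1. \tag{11}$$

**Passage to the limit.** Fix $t>0$ and let $n\to\infty$. By Lemma 4(ii), $Y'(t)=w[\partial_t\eta_t]$ converges in $L^2$, with limit $U'(t)$ on $\Omega^c$. The norms $\|J(t)\|_2\le\|\gamma_t\|_\infty\|\sigma_n\|_2$ are bounded. By (6) and Lemma 4(iii),
$$J(t)\longrightarrow Lv[\gamma_t]+U'(t)=0\qquad\text{weakly in }L^2(\Omega^c).$$
Lemma 4(iii) also gives $\|\nabla U(t)\|_{L^2(\Omega^c)}\le\liminf_n\|\nabla Y(t)\|_2$. Fatou's lemma in $t$ turns (10) and (11) into
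$$
\begin{aligned}
\int_{\Omega^c}\int_0^\infty t|\nabla U|^2\,dt\,d\mu&\le K_\nabla\, a\|f\|_1,\\
\int_{\Omega^c}\int_0^\infty t\big(|U'|^2+|\nabla U|^2\big)\,dt\,d\mu&\le K\,a\|f\|_1 .
\end{aligned}
$$
By (2), Theorem 3 holds with $L$ in place of $\Delta$.

As $\varepsilon\to0$, the functions $U'$ and $\nabla U$ converge to $\partial_tP_tf$ and $\nabla P_tf$ in $L^2([1/m,m]\times M)$, for every $m$. Fatou's lemma along a subsequence gives the theorem for $f\in L^1\cap L^2$.

For $f\in L^1$, choose $f_j\in L^1\cap L^2$ tending to $f$ in $L^1$. The functions $P_tf_j$ are harmonic on $(0,\infty)\times M$ and converge to $P_tf$ in $L^1_{\rm loc}$. By interior elliptic estimates they converge in $C^1_{\rm loc}$. One more application of Fatou's lemma completes the proof. ∎

## 5. The lower bound in Theorem 1

Let $M_0=\mathbb R_x\times\mathbb R_y\times(\mathbb R/\mathbb Z)_\vartheta$, with the metric
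$$\tfrac23\cosh^2y\;dx^2+dy^2+\tfrac32\cosh^{-6}y\;d\vartheta^2 .$$
The projection to the Euclidean $(x,y)$-plane is proper and Lipschitz, so $M_0$ is complete. Each warping function $h$ has $h'/h$ and $h''/h$ bounded, so the sectional curvature is bounded.

Put $q(y)=\cosh^{-2}y$. The volume is $q\,dx\,dy\,d\vartheta$. On functions independent of $\vartheta$,
$$\Delta=-\tfrac32q\,\partial_x^2+B,\qquad B=-q^{-1}\partial_y(q\,\partial_y)=-\partial_y^2+2\tanh y\;\partial_y .$$

The idea is that mass placed at large $y$ drifts towards $y=0$ at speed $2$, and hardly diffuses in $x$ before it arrives. This lets us prescribe a different arrival time at each $x$.

Assume $W=\|S_\nu^\nabla\|_{M_0}<\infty$. Restricting $\nu$ does not increase $W$. By monotone convergence, we may therefore assume that $\nu$ is supported in $[-4^m,4^m]$ for some integer $m\ge1$. In this section $z=\frac12+i\xi$ and $R=1+|\xi|$. Define
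$$K_\xi(x,r)=\operatorname{sgn}(x)\int_0^\infty(r+t)^{z-1}\eta_{|x|}(t)\,dt .$$

### 5.1. Reduction to the line

**Lemma 6.** *Let $0<\ell\le1$, and let $r:[0,\ell)\to[\frac12,2]$ be a step function. Put*
$$
X_\xi(x)=\int_0^\ell K_\xi\big(x-x',r(x')\big)\,dx',\qquad
X(x)=\Big(\int\frac{|X_\xi(x)|^2}{|\Gamma(z)|^2}\,d\nu(\xi)\Big)^{1/2}.
$$
*Then $\lambda\,|\{x\in[0,\ell):X(x)>\lambda\}|\le CW$ for all $\lambda>0$.*

*Proof.* For $T\ge1$, let $\Delta_T=-\frac32q\,\partial_x^2+TB$. On $\{|y|\le1\}$ we have $|\nabla h|\ge\frac12|\partial_xh|$. Rescaling $x$ by $\sqrt T$ therefore gives, for $f=f(x,y)$,
$$
\lambda\,\mu\Big\{|y|\le1,\ \Big(\int|\partial_x\Delta_T^{-z}f|^2d\nu\Big)^{1/2}>\lambda\Big\}\le2W\|f\|_1. \tag{12}
$$

For a number $r>0$, choose $0\le p_{T,r}\in C_c^\infty((2Tr,2Tr+1))$ with $\int p_{T,r}\,q\,dy=1$. For $s>0$ and $k\in\mathbb R$, let
$$u_T=\big(s+\tfrac32k^2q+TB\big)^{-1}p_{T,r}\ \ge0\qquad\text{in }L^2(q\,dy).$$
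We claim that
$$
\int_{-1}^1u_T\,dy\le\frac C{s+k^2},\qquad\text{and}\qquad
\lim_{T\to\infty}u_T(y)=\frac{e^{-sr}}{2(s+k^2)}\ \text{ uniformly for }|y|\le1. \tag{13}
$$

Pairing the equation for $u_T$ with $1\in\operatorname{Dom}B$ gives $\int(s+\frac32k^2q)\,u_T\,q\,dy=1$. This proves the first assertion. It also shows that $T\int|(qu_T')'|\,dy\le2$. Since $qu_T'$ is integrable, it follows that $|qu'_T|\le2/T$. Thus
$$|u_T(y)-u_T(0)|\le\frac{2|y|}{T\,q(y)}. \tag{14}$$

Next let $\zeta=(\cosh y)^{-\delta}$, where $\delta>0$ solves $T(2\delta+\delta^2)=s$. Then $\zeta\in\operatorname{Dom}B$, and direct differentiation gives $(s+TB)\zeta=(s+T\delta)q\zeta$. Pairing the equation with $\zeta$ gives
$$\big(s+T\delta+\tfrac32k^2\big)\int u_T\,\zeta\,q^2\,dy=\int p_{T,r}\,\zeta\,q\,dy .$$
As $T\to\infty$ we have $T\delta\to s/2$, so the right side tends to $e^{-sr}$. By (14), the integral on the left is $u_T(0)\int\zeta q^2dy+O(1/T)$. Moreover $\int\zeta q^2dy\to\int q^2dy=\frac43$. Together with (14), this proves (13).

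Let $\phi\in C_c^\infty(\mathbb R)$, with Fourier transform $\mathcal F\phi$. We apply the spectral theorem to the formula
$$\tau^{-z}=\frac{\sin\pi z}\pi\int_0^\infty\frac{s^{-z}}{s+\tau}\,ds\qquad(\tau>0),$$
whose partial integrals are $O(\tau^{-1/2})$. Taking the Fourier transform in $x$, we find
$$
\partial_x\Delta_T^{-z}(\phi\otimes p_{T,r})(x,y)
=\frac{\sin\pi z}{2\pi^2}\int_{\mathbb R}\int_0^\infty ik\,e^{ikx}\,\mathcal F\phi(k)\,s^{-z}u_T(y)\,ds\,dk .
$$
We have $|k|\int_0^\infty s^{-1/2}(s+k^2)^{-1}ds=\pi$. So (13) allows us to let $T\to\infty$ by dominated convergence. The supremum of the error over $x\in\mathbb R$ and $|\xi|\le4^m$ tends to $0$ in $L^1([-1,1],dy)$.

To identify the limit, note that
$$
\frac{\sin\pi z}\pi\int_0^\infty\frac{s^{-z}e^{-sr}}{s+k^2}\,ds=\frac1{\Gamma(z)}\int_0^\infty(r+t)^{z-1}e^{-tk^2}dt.
$$
Also, $ike^{-tk^2}$ is the Fourier transform of $-\frac12\operatorname{sgn}(x)\eta_{|x|}(t)$. The limit is therefore
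$$-\frac1{4\Gamma(z)}\,\big(K_\xi(\cdot,r)*\phi\big)(x).$$

Let the step function take the value $r_j$ on the interval $E_j$. Apply (12) to $f=\sum_j\phi_j\otimes p_{T,r_j}$ with $\phi_j\in C_c^\infty(\mathbb R)$, and let $T\to\infty$. Then let $\phi_j\to\mathbf 1_{E_j}$ in $L^1$. Since $|K_\xi(x,r_j)|\le\sqrt2$, the convolutions converge uniformly, and the lemma follows. ∎

### 5.2. Random arrival times

For $0<|x|\le1$ and $\frac12\le r\le2$, we have
$$|K_\xi(x,r)|\le C\min\big(1,(Rx^2)^{-1}\big), \tag{15}$$
$$|K_\xi(x,r)-\operatorname{sgn}(x)\,r^{z-1}|\le CR^{1/2}|x|. \tag{16}$$

For (15), the bound $C$ holds because $\eta_{|x|}$ is a probability density. Integration by parts and scaling give the other bound:
$$|K_\xi(x,r)|\le\frac1{|z|}\int_0^\infty(r+t)^{1/2}|\eta_{|x|}'(t)|\,dt\le\frac CR\big(x^{-2}+|x|^{-1}\big).$$
For (16), use $|(r+t)^{z-1}-r^{z-1}|\le C\min(1,Rt)$ and $\eta_{|x|}(t)\le|x|t^{-3/2}$.

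By (15), $|X_\xi|\le CR^{-1/2}$ on $[0,\ell)$. Since $|\Gamma(z)|^{-2}\asymp e^{\pi|\xi|}$, every step function as in Lemma 6 satisfies
$$X\le CN(\nu)\quad\text{on }[0,\ell). \tag{17}$$

We now choose a step function for which (17) is sharp on average. Assign independent uniform signs $\omega_I=\pm1$ to the dyadic subintervals $I$ of $[0,\ell)$. Let $I_j(x)$ be the one of length $\ell2^{-j}$ containing $x$, and set
$$\log r(x)=\sum_{j=1}^m4^{-j}\,\omega_{I_j(x)} .$$
Then $|\log r|\le\frac13$.

Fix $x\in[0,\ell)$ and $|\xi|\le4^m$. Let $j\ge1$ be the least integer with $|\xi|\le4^j$, so that $4^{j-1}\le R\le2\cdot4^j$. Let $I$ be the dyadic sibling of $I_j(x)$. We estimate how much $X_\xi(x)$ changes when only $\omega_I$ is flipped.

The flip changes $r$ only on $I$. There $r=r_0\exp(\omega_I4^{-j})$, where $r_0$ does not depend on $\omega_I$. On $I$, the function $\log r_0$ differs from a constant by at most $4^{-j}/3$. Hence
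$$\Big|\int_Ir_0^{z-1}\,dx'\Big|\ge e^{-1/6}\cos(\tfrac13)\,|I|\ge\tfrac12|I| .$$

The flip changes $r^{z-1}$ by $\pm2r_0^{z-1}\sinh((z-1)4^{-j})$. We have
$$|\sinh((z-1)4^{-j})|^2=\sinh^2(4^{-j}/2)+\sin^2(\xi4^{-j})\ge\tfrac1{64}.$$
For $j=1$ the first term gives this bound. For $j\ge2$ the second term does, because $\frac14<|\xi|4^{-j}\le1$.

For $x'\in I$, the sign of $x-x'$ is constant and $R^{1/2}|x-x'|\le3\ell$. By (16), the flip changes $X_\xi(x)$ by at least $(\frac18-C\ell)|I|$ in modulus. Fix an absolute $\ell\in(0,1]$ for which this is at least $|I|/16$. Then
$$\mathbb E|X_\xi(x)|^2\ge(|I|/32)^2\ge c/R .$$

Integrate this in $x$, and in $\xi$ against $|\Gamma(z)|^{-2}d\nu$. We find a choice of signs with $\int_0^\ell X^2dx\ge cN(\nu)^2$. By (17) and Lemma 6,
$$
cN(\nu)^2\le\int_0^{CN(\nu)}2\lambda\,\big|\{x\in[0,\ell):X(x)>\lambda\}\big|\,d\lambda\le C'\,W\,N(\nu).
$$
Since $\nu$ has compact support, $N(\nu)$ is finite. Therefore $W\ge c'N(\nu)$, with $c'$ independent of $m$. This completes the proof of Theorem 1. ∎

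## 6. Proof of Corollary 2

For $\psi(y)=y^{k/2}e^{-y^\alpha}$ we have $\widehat\psi(\xi)=\alpha^{-1}\Gamma((k/2+i\xi)/\alpha)$. Let $\nu$ be the measure in (1), and put $\delta=1/\alpha-1$. By Stirling's formula, $N(\nu)^2$ is comparable to
$$\int_0^\infty(1+\xi)^{k/\alpha-2}\,e^{-\pi\delta\xi}\,d\xi, \tag{18}$$
uniformly for $(k,\alpha)$ in compact subsets of $(0,\infty)\times(0,1]$.

If $\alpha<1$, then $\delta>0$ and (18) is finite. This gives (a); the Poisson functions correspond to $\alpha=\frac12$.

For $k=1$ we have $g_\psi^\nabla=\mathcal H_\alpha$, and (18) becomes $\int_0^\infty(1+\xi)^{\delta-1}e^{-\pi\delta\xi}d\xi$. Let $0<\delta\le1$. On $[0,1/\delta]$ the integrand is comparable to $(1+\xi)^{-1}$, and the rest of the integral is $O(1)$. So the integral is comparable to $\log(e/\delta)$, which gives (b). For $\delta=0$ it diverges, which gives (c).

Finally, (d) is the upper bound of Theorem 1 for a point mass $\nu$. ∎
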